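\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\newtheorem{teorema}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[teorema]{Lemma}
\newtheorem{propos}[teorema]{Proposition}
\newtheorem{corol}[teorema]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\Re{{\sf Re}\,}
\def\Crt{{\rm Crt}}
\def\supp{{\rm supp}\,}
\def\oli{\overline}
\def\p{\partial}

\title{Weakly complete surfaces without real analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32U10, 32E05; Secondary 32E40, 32U40, 32V40}
\keywords{Weakly complete surfaces, Grauert type surfaces, Pluriharmonic functions, Levi problem}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected noncompact complex manifold of dimension $2$ with a plurisubharmonic (psh) exhaustion function, i.e. a psh function $\rho:X\to[-\infty,+\infty)$ whose sublevel sets $\{\rho<c\}$ are relatively compact.

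For real analytic $\rho$, Mongodi, Slodkowski and Tomassini showed in \cite{mst} that $X$ is a modification of a Stein space, or is proper over an open curve, or is \emph{of Grauert type}, meaning that the regular levels of $\rho$ are Levi-flat with dense leaves. In the third case they found a proper pluriharmonic function, defined outside a compact curve or on a double cover. In \cite{fine} they proved that the levels of this function are connected and that the compact curves in them are negative.

Real analyticity is a true restriction, as an example of Brunella shows \cite{Bru}. Without it, classification results were obtained for subdomains of the surfaces above \cite{Mo,MS}, for exhaustions which are real analytic outside a compact set, and for smooth exhaustions when the minimal kernel is all of $X$ \cite{MT}. Recently Chen and Xiao proved that a normal surface with a psh exhaustion also has a smooth one \cite[Theorem 1.3]{CX}; we do not use their result.

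The purpose of this paper is to obtain the classification, together with the connectedness of the levels, with no assumption on $\rho$.

\begin{theorem*}
Let $X$ be a connected noncompact complex surface with a psh exhaustion function, not necessarily continuous. Exactly one of the following holds.
\begin{enumerate}[i)]
\item $X$ is a modification of a normal Stein surface.
\item $X$ has a proper holomorphic map onto an open Riemann surface.
\item There are a compact set $K\subset X$ and a proper pluriharmonic function $\chi:X\setminus K\to(a,b)$, $-\infty\le a<b\le+\infty$, all of whose levels are connected and whose regular levels are foliated by dense complex leaves. The psh functions on $X\setminus K$ are the convex functions of $\chi$. Moreover, either
\begin{itemize}
\item[iii.1)] $K$ is empty and $X$ has two ends, or
\item[iii.2)] $K$ is nonempty and connected, $X$ has one end, $\chi$ tends to $a$ at $K$ and to $b$ at infinity, and every continuous psh function on $X$ is constant on $K$.
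\end{itemize}
The set $K$ is unique, and $\chi$ is unique up to an affine change.
\end{enumerate}
\end{theorem*}

In Section 2 we extend the connectedness theorem \cite[Theorem 3.1]{fine} to every dimension and remove its Grauert type hypothesis: a proper pluriharmonic function has connected levels unless the manifold is proper over a Riemann surface.

Section 3 contains the analytic part of the proof. We show that certain positive currents with compact support have psh potentials vanishing on the boundary of $\{\rho<c\}$. These potentials are pluriharmonic near the boundary, and this takes the place of real analyticity.

In Section 4 we give criteria for cases i) and ii), and in Section 5 we prove the Main Theorem.

Section 6 deals with consequences and examples. In particular, a psh function which is smooth and strictly psh near a single point forces case i).

\section{Level sets of pluriharmonic functions}\label{level}

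We put $d^c=i(\oli\p-\p)$. A connected complex manifold is called \emph{fibred} if it has a proper holomorphic map with connected fibres onto an open Riemann surface. By Stein factorization, case ii) of the Main Theorem says that $X$ is fibred.

A nonconstant pluriharmonic function $\chi$ is locally the real part of a holomorphic function $f$, unique up to an imaginary constant, and $df=d\chi+i\,d^c\chi$. The connected components of the fibres of these local functions generate an equivalence relation, whose classes we call \emph{leaves}. In a regular level they are the leaves of the Levi foliation. A \emph{compact leaf} is a leaf which is a compact analytic set.

\begin{teorema}\label{levels}
Let $W$ be a connected complex manifold of dimension $n\ge2$ and $\chi:W\to(a,b)$ a nonconstant proper pluriharmonic function. Exactly one of the following holds:
\begin{enumerate}
\item $W$ is fibred;
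\item every level of $\chi$ is connected, and every leaf contained in a regular level is dense in that level.
\end{enumerate}
Case $(1)$ occurs as soon as $W$ contains a fibred open set. In case $(2)$ the psh functions on $W$ are the functions $\lambda\circ\chi$ with $\lambda:(a,b)\to\R$ convex; in particular the pluriharmonic ones are affine in $\chi$.
\end{teorema}

For K\"ahler manifolds, alternatives of this kind go back to Simpson \cite{Sim} and Napier and Ramachandran \cite{NR}. The deduction of the last assertion from (2) is known, see \cite{mst} and \cite[Theorem 3.2]{DT}.

Note that $\chi$ is open and proper, hence onto. The critical set $\Crt(\chi)$ is analytic and the functions $f$ are locally constant on it. So each of its connected components is compact and lies in a leaf, and the critical values are discrete. We begin with three lemmas.

\begin{lemma}\label{glue}
\begin{enumerate}[a)]
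\item If $V'$ is fibred and $V\subset V'$ is a fibred open set, every fibre of $V$ is a fibre of $V'$.
\item A connected noncompact manifold covered by fibred open sets, whose fibres are pairwise equal or disjoint, is fibred.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Let $\pi$, $\pi'$ be the two maps. The base of $\pi'$ is noncompact, so $\pi'$ is constant on the fibres of $\pi$, and $\pi'=g\circ\pi$ on $V$ with $g$ holomorphic and nonconstant. Since $g$ has discrete fibres, a fibre of $\pi$ is open and closed in a fibre of $\pi'$.

b) Let $R$ be the space of fibres. Each fibre is compact and has a fundamental system of saturated neighbourhoods, so $R$ is Hausdorff. The bases of the given maps are open subsets of $R$. Their complex structures agree, because a function on one of them is holomorphic exactly when its pull-back is. Properness is local on $R$.
\end{proof}

The next lemma is a local version, in any dimension, of \cite[Theorem 3.5]{fine}.

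\begin{lemma}\label{local}
Let $f$ be a nonconstant holomorphic function near $p\in\C^n$, with $f(p)=0$. There are arbitrarily small open neighbourhoods $P$ of $p$ such that
\begin{enumerate}[a)]
\item $P\cap\{\Re f>0\}$ has finitely many connected components;
\item if $E$ is one of them and $\zeta_k\to0$ with $\Re\zeta_k>0$, then every point of $P\cap\{f=0\}$ is a limit of points of $E\cap\{f=\zeta_k\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take coordinates $(z',z_n)$ centred at $p$ with $f(0,z_n)\not\equiv0$. There are arbitrarily small $P$ such that $\Phi=(z',f):P\to B\times\D$ is a finite branched covering with $\Phi^{-1}(0)=\{p\}$, where $B$ is a ball and $\D$ a disc, both centred at $0$. Let $\D^+=\D\cap\{\Re\zeta>0\}$. Each component $E$ of $\Phi^{-1}(B\times\D^+)$ is a branched covering of $B\times\D^+$, which proves a).

Let $Q(z',\zeta;t)$ be the monic polynomial in $t$ whose roots are the $z_n$-coordinates of the points of $E$ over $(z',\zeta)$, with multiplicities. Its coefficients are bounded and holomorphic on $B\times\D^+$. It suffices to prove b) along a subsequence of any given subsequence, so we may assume that $q_k(z)=Q(z',\zeta_k;z_n)$ converges locally uniformly on $B\times\C$ to a function $q$, a monic polynomial in $z_n$. The zero set of $q_k$ is $E\cap\{f=\zeta_k\}$. Also $q(p)=0$, because the points of $\Phi^{-1}(0,\zeta_k)$ tend to $p$.

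An irreducible component $Z$ of $P\cap\{f=0\}$ is mapped onto $B$ by $z'$, so it contains $p$. The $q_k$ have no zeros on $Z$. By Hurwitz's theorem, applied to holomorphic discs in $Z$ through $p$, we get $q\equiv0$ on $Z$. Now b) follows from the continuity of the roots of monic polynomials.
\end{proof}

We call \emph{slab over $I$} a connected component of $\chi^{-1}(I)$, where $I$ is an open interval without critical values. By Ehresmann's theorem there are finitely many slabs over $I$, and each is the product of $I$ with a compact connected manifold.

\begin{lemma}\label{slab}
Let $E$ be a slab. Either every leaf in $E$ is dense in its level of $\chi|_E$, or there are $\tau>0$ and $g\in\mathcal O(E)$ which is locally of the form $\exp(2\pi f/\tau)$ with $\Re f=\chi$. In the second case all the leaves in $E$ are compact.
\end{lemma}
\begin{proof}
The closed form $d^c\chi$ has the same group of periods on $E$ and on each level of $\chi|_E$, where it has no zeros and defines the foliation. If this group is dense in $\R$, the leaves are dense, by the classical theory of nonsingular closed $1$-forms on compact connected manifolds \cite[Chapter 9]{CC}. Otherwise it is contained in some $\tau\Z$, and $\exp(2\pi f/\tau)$ continues to a single-valued function $g$. As $|g|=e^{2\pi\chi/\tau}$, the fibres of $g$ are compact.
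\end{proof}

\begin{propos}\label{allcompact}
If $\chi$ has a compact leaf, $W$ is fibred.
\end{propos}
\begin{proof}
Let $L$ be a compact leaf. As in \cite[Lemma 2.2]{fine}, the local functions $f$, normalized to be real on $L$, glue to a holomorphic function near $L$. Since $L$ is a compact connected component of a fibre, this function maps a connected neighbourhood of $L$ properly onto a disc. By Stein factorization, $L$ has a fibred neighbourhood whose fibres are compact leaves. Thus the union $U$ of the compact leaves is open. By Lemma \ref{glue} it remains to show that $U$ is closed.

Let $x\in\oli U$; we may assume $\chi(x)=0$. Take $\epsilon>0$ such that there are no critical values $t$ with $0<|t|<\epsilon$. Since $U$ is open and $\chi^{-1}(0)$ is nowhere dense, after a change of sign $x$ lies in the closure of a slab $E$ over $(0,\epsilon)$ which meets $U$. Let $g$ be given by Lemma \ref{slab}, and choose $x_k\in E$ with $x_k\to x$ and $g(x_k)\to w$. Put
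$$A_k=\{y\in E\ :\ g(y)=g(x_k)\},\qquad A=\bigcap_m\oli{\bigcup_{k\ge m}A_k}\;.$$
Then $A$ is a compact subset of $\chi^{-1}(0)$ containing $x$.

Fix $p\in A$, take $f$ with $\Re f=\chi$ and $f(p)=0$, and take $P$ as in Lemma \ref{local} with $|f|<\epsilon$ on $P$. The set $E\cap P$ is a finite union of components $E_i$ of $P\cap\{\Re f>0\}$, and $g=\kappa_i\exp(2\pi f/\tau)$ on $E_i$ with $\kappa_i$ constant. Every $y\in A\cap P$ satisfies $\kappa_i\exp(2\pi f(y)/\tau)=w$ for some $i$, so $f$ takes finitely many values on $A\cap P$.

On the other hand, for some $i$ and along a subsequence, there are $y_k\in A_k\cap E_i$ tending to $p$. As $E_i\cap\{f=f(y_k)\}\subset A_k$, Lemma \ref{local} gives $P\cap\{f=0\}\subset A$. Hence $A=\{f=0\}$ near $p$. So $A$ is a compact analytic set whose connected components are leaves, and $x\in U$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{levels}.}
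If $W$ contains a fibred open set, $\chi$ is constant on its fibres. One of them lies in a regular level and is a compact leaf. Then (2) fails, and (1) holds by Proposition \ref{allcompact}.

Assume now that $W$ is not fibred, so that there is no compact leaf. Fix $t\in(a,b)$ and a small $\epsilon>0$. For a slab $E$ over $(t,t+\epsilon)$ put $Y_E=\oli E\cap\chi^{-1}(t)$. This is the decreasing intersection of the compact connected sets $\oli{E\cap\{\chi<s\}}$, $s>t$, so it is nonempty and connected. The sets $Y_E$ cover $\chi^{-1}(t)$, because $\chi$ is open, and each is a union of leaves, by Lemma \ref{local}.

Suppose that $Y_E\cap Y_{E'}$ contains a leaf $L$. If $L\subset\Crt(\chi)$, then $L$ is a connected component of $\Crt(\chi)$, hence a compact leaf, which is excluded. So $L$ contains a regular point. This point has small neighbourhoods in which $\{\chi>t\}$ is connected, whence $E=E'$.

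Therefore the sets $Y_E$ are the connected components of $\chi^{-1}(t)$. The same is true for the slabs over $(t-\epsilon,t)$. Consequently $\{|\chi-t|<\epsilon\}$ is a finite disjoint union of open sets, each of which meets every level over $(t-\epsilon,t+\epsilon)$ in a nonempty connected set. As in \cite[Lemma 3.7]{fine}, the space of connected components of levels is then a connected covering space of $(a,b)$, so it has one sheet. Together with Lemma \ref{slab} this proves (2).

Finally let $u$ be psh and $\lambda(t)=\max\{u(x):\chi(x)=t\}$. The maximum principle, applied to $u$ minus affine functions of $\chi$, shows that $\lambda$ is convex. It is finite, since $u$ is not $-\infty$ on an open set. In a regular level, $u$ is constant on the leaf through a maximum point, hence on the whole level by density and upper semicontinuity. So the psh functions $u$ and $\lambda\circ\chi$ agree almost everywhere, hence everywhere. Conversely, convex functions of $\chi$ are psh. \hfill$\Box$

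\section{A Dirichlet problem on the sublevel sets}\label{dirichlet}

From now on $X$ and $\rho$ are as in the Main Theorem. Replacing $\rho$ by $\max(\rho,0)$, we assume that $\rho$ is locally bounded, and we write $\Omega_c=\{\rho<c\}$.

We call a current $T$ \emph{admissible} if it is the weak limit of smooth $(1,1)$-forms $\gamma_k\ge0$, supported in a fixed compact set, such that $dd^c\gamma_k\to0$ uniformly.

\begin{teorema}\label{potential}
Let $T$ be an admissible current. For all large $c$ there is a psh function $v\le0$ on $\Omega_c$ which satisfies $dd^cv=T$ and tends to $0$ at $\p\Omega_c$.
\end{teorema}

Fix a Hermitian form $\omega$ on $X$ and define $\Delta$ by $(\Delta u)\,\omega^2=dd^cu\wedge\omega$. This operator is elliptic and has no term of order zero. It therefore satisfies the maximum principle, and its Dirichlet problem is uniquely solvable on smoothly bounded open sets $D\Subset X$. For real $(1,1)$-forms $\beta$ with $\beta\wedge\omega=0$, the quantity
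$$\|\beta\|^2=-\int\beta\wedge\beta$$
is a positive constant times the squared $L^2$ norm. This is where the dimension $2$ is used; no K\"ahler condition is needed.

The following identity combines the argument by which Grauert and Riemenschneider produce pluriharmonic functions \cite{GR} with the Hodge index argument used by Buchdahl \cite{Bu} and Lamari \cite{La} on compact surfaces.

\begin{lemma}\label{stokes}
Let $D\Subset X$ be an open set with smooth boundary and defining function $r$, and let $\gamma$ be a smooth real $(1,1)$-form with compact support in $D$. Suppose that $v\in C^\infty(\oli D)$ is locally constant on $\p D$ and that $dd^cv\wedge\omega=\gamma\wedge\omega$. Write $dv=h\,dr$ along $\p D$. Then
$$\|\gamma-dd^cv\|^2+\int_D\gamma\wedge\gamma+\int_{\p D}h^2\,d^cr\wedge dd^cr=2\int_Dv\,dd^c\gamma\;.$$
\end{lemma}
\begin{proof}
Expanding the square and using Stokes' theorem, we get
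$$-\|\gamma-dd^cv\|^2=\int_D\gamma\wedge\gamma-2\int_Dv\,dd^c\gamma+\int_{\p D}d^cv\wedge dd^cv\;.$$
Near each boundary component $v=\mathrm{const}+hr$ with $h$ smooth. The restrictions of $d^cv$ and $dd^cv$ to $\p D$ are $h\,d^cr$ and $h\,dd^cr+dh\wedge d^cr$, and their product is $h^2d^cr\wedge dd^cr$.
\end{proof}

To pass to the sets $\Omega_c$ we use the following regularization theorem \cite[Theorem 2]{BK}, see also \cite{De}.
\begin{itemize}
\item[(R1)] On every open set $U\Subset X$, a locally bounded psh function $\rho$ on $X$ is the decreasing limit of smooth functions $\rho_j$ with $dd^c\rho_j\ge-\epsilon_j\omega$, where $\epsilon_j>0$ decreases to $0$.
\end{itemize}

\begin{propos}\label{key}
Let $\Omega=\Omega_c$. For every smooth real $(1,1)$-form $\gamma$ with compact support in $\Omega$ there is $v_\gamma\in C^\infty(\Omega)$, tending to $0$ at $\p\Omega$, such that $dd^cv_\gamma\wedge\omega=\gamma\wedge\omega$ and
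\begin{equation}\label{ineq}
\|\gamma-dd^cv_\gamma\|^2+\int_\Omega\gamma\wedge\gamma\le2\int_\Omega v_\gamma\,dd^c\gamma\;.
\end{equation}
If $\gamma\ge0$, then $v_\gamma\le0$ and $\int_\Omega|v_\gamma|\,\omega^2\le C\int_\Omega\gamma\wedge\omega$, with $C$ independent of $\gamma$.
\end{propos}
\begin{proof}
Take a smoothly bounded open set $G$ with $\Omega\Subset G\Subset X$, functions $\rho_j$ as in (R1) near $\oli G$, and $p\in C^\infty(\oli G)$ with $p\ge0$ and $\Delta p=1$. Choose regular values $c_j<c$ of $\rho_j+\epsilon_jp$ increasing to $c$, and put
$$r_j=\rho_j+\epsilon_jp-c_j,\qquad D_j=\{x\in G\ :\ r_j(x)<0\}\;.$$
The $r_j$ are uniformly bounded and decrease to $\rho-c$. They satisfy $\Delta r_j\ge0$ and $dd^cr_j\ge-C_1\epsilon_j\omega$. The sets $D_j\Subset\Omega$ are smoothly bounded and increase to $\Omega$.

Let $\theta\ge0$ be a test function on $G$ equal to $1$ on $\Omega$. Since $r_j=0$ on $\p D_j$, Stokes' theorem gives
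\begin{equation}\label{flux}
\begin{split}
\int_{\p D_j}d^cr_j\wedge\omega&=\int_{D_j}\big(dd^cr_j\wedge\omega-r_j\,dd^c\omega\big)\\
&\le\int_Gr_j\,dd^c(\theta\omega)-\int_{D_j}r_j\,dd^c\omega\le C_2\;.
\end{split}
\end{equation}

Let $S=\supp\gamma$. For $j$ so large that $S\subset D_j$, let $v_j$ solve $dd^cv_j\wedge\omega=\gamma\wedge\omega$ on $D_j$ with zero boundary values.

\medskip

Suppose first that $\gamma\ge0$, and let $v_G$ solve the same problem on $G$. By the maximum principle $v_G\le v_{j+1}\le v_j\le0$ on $D_j$. By elliptic regularity the $v_j$ converge in $C^\infty_{\rm loc}(\Omega)$ to a function $v_\gamma\ge v_G$. The Fredholm alternative provides $g\in C^\infty(\oli G)$ with $dd^c(g\omega)=\omega^2$ and $g=0$ on $\p G$. Then $\int_Gv_G\,\omega^2=\int_Gg\,\gamma\wedge\omega$, which gives the $L^1$ bound.

On $S$ the $v_j$ are uniformly bounded, and $r_j\le-\delta$ for some $\delta>0$ and all large $j$. So there is $A$, depending on $\gamma$ but not on $j$, with $Ar_j\le v_j$ on $S$. Since $\Delta(Ar_j-v_j)\ge0$ on $D_j\setminus S$, we obtain
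\begin{equation}\label{barrier}
|v_j|\le-Ar_j\le A(c-\rho)\qquad\text{on }D_j\;.
\end{equation}

Let $x\in\p\Omega$, so that $\rho(x)\ge c$. Extend $|v_j|$ by $0$ outside $D_j$. This is a Lipschitz weak subsolution of $\Delta$ on $X\setminus S$, and it is at most $A|\rho-\rho(x)|$ by \eqref{barrier}. The local maximum estimate for subsolutions \cite[Theorem 8.17]{GT} gives, on small coordinate balls,
$$\sup_{B(x,R)}|v_j|\le C_3A\Big(R^{-4}\int_{B(x,2R)}|\rho-\rho(x)|^2\,\omega^2\Big)^{1/2},$$
with $C_3$ independent of $j$ and $R$. The right-hand side tends to $0$ with $R$, because $\rho$ is locally bounded, upper semicontinuous and satisfies the submean inequality. Thus $v_\gamma$ tends to $0$ at $x$.

\medskip

A general $\gamma$ is a difference of two semipositive test forms on $\Omega$. By linearity, the convergence $v_j\to v_\gamma$, the boundary behaviour and \eqref{barrier} remain true. By \eqref{barrier}, $dv_j=h_j\,dr_j$ along $\p D_j$ with $|h_j|\le A$. For every $(1,1)$-form $\eta\ge0$, the form $d^cr_j\wedge\eta$ is nonnegative on the oriented boundary $\p D_j$. Hence, by \eqref{flux},
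$$\int_{\p D_j}h_j^2\,d^cr_j\wedge dd^cr_j\ge-C_1\epsilon_j\int_{\p D_j}h_j^2\,d^cr_j\wedge\omega\ge-C_1C_2A^2\epsilon_j\;.$$
We insert this in Lemma \ref{stokes} and let $j\to\infty$. Fatou's lemma gives \eqref{ineq}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{potential}.}
Let $\gamma_k\to T$ be as in the definition, with supports in a compact set $S\subset\Omega=\Omega_c$, and put $v_k=v_{\gamma_k}\le0$. The masses of the $\gamma_k$ are bounded, so the $v_k$ are bounded in $L^1(\Omega)$. Since $\gamma_k\wedge\gamma_k\ge0$ and $dd^c\gamma_k\to0$ uniformly, \eqref{ineq} shows that $\gamma_k-dd^cv_k\to0$ in $L^2(\Omega)$. A subsequence of $(v_k)$ converges to a distribution $v\le0$ with $dd^cv=T$, which is therefore a psh function. The convergence is locally uniform on $\Omega\setminus S$, where $\Delta v_k=0$.

Let $S'\subset\Omega$ be a compact neighbourhood of $S$, and let $\gamma'\ge0$ be a test form on $\Omega$ with $\gamma'\wedge\omega>0$ on $S'$. Then $v_{\gamma'}<0$ on $S'$, since a zero would be a maximum point with $\Delta v_{\gamma'}>0$. So $Av_{\gamma'}\le v_k$ on $\p S'$ for some $A$ independent of $k$. By the maximum principle the same holds on $\Omega\setminus S'$. Hence $Av_{\gamma'}\le v\le0$ there, and $v$ tends to $0$ at $\p\Omega$. \hfill$\Box$

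\section{Holomorphically convex surfaces}\label{convex}

\begin{teorema}\label{criteria}
\begin{enumerate}
\item If $X$ carries no nonzero admissible current, it is a modification of a normal Stein surface.
\item If $X$ contains a fibred open set, it is fibred.
\end{enumerate}
\end{teorema}

For smooth $\rho$, part (2) is Nishino's theorem \cite{Ni}. Part (1) starts from a Hahn--Banach argument of the kind used in \cite{La} and \cite{Sib}.

\begin{lemma}\label{hb}
If $X$ carries no nonzero admissible current, then on every open set $U\Subset X$ there is a psh function $\psi$ with $dd^c\psi\ge\omega$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the cone of semipositive test $(1,1)$-forms on $U$. There is a constant $M$ such that
$$\int\gamma\wedge\omega\le M\|dd^c\gamma\|_\infty\qquad\text{for all }\gamma\in\mathcal C\;.$$
Otherwise we would find $\gamma_k\in\mathcal C$ of mass $1$ with $\|dd^c\gamma_k\|_\infty\to0$, and a weak limit would be a nonzero admissible current.

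For a real test $4$-form $\alpha$ on $U$ put
$$q(\alpha)=\inf_{\gamma\in\mathcal C}\Big(M\|\alpha+dd^c\gamma\|_\infty-\int\gamma\wedge\omega\Big)\;.$$
This functional is sublinear, and $|q(\alpha)|\le M\|\alpha\|_\infty$. By the Hahn--Banach theorem there is a distribution $\psi$ with $\langle\psi,\alpha\rangle\le q(\alpha)$ for all $\alpha$. Taking $\alpha=-dd^c\gamma$ gives $\langle\psi,dd^c\gamma\rangle\ge\int\gamma\wedge\omega$ for all $\gamma\in\mathcal C$, that is, $dd^c\psi\ge\omega$.
\end{proof}

We also need Demailly's approximation theorem \cite[Proposition 3.7]{De}. It is stated there on compact manifolds; the proof patches finitely many local approximations and applies equally to relatively compact open sets.
\begin{itemize}
\item[(R2)] If $dd^c\psi\ge\omega$ on $U$ and $U'\Subset U$, there is a psh function $\psi'$ on $U'$ with $dd^c\psi'\ge\omega/2$ which is smooth outside a nowhere dense analytic set $Z$. Locally $\psi'=\kappa\log\sum|g_i|^2+O(1)$, where $\kappa>0$ and the $g_i$ are finitely many holomorphic functions with common zero set $Z$.
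\end{itemize}

\begin{lemma}\label{oneconvex}
If $X$ carries no nonzero admissible current, every compact set $L\subset X$ lies in a $1$-convex open set.
\end{lemma}
\begin{proof}
Let $c>\max_L\rho$ and $\Omega_{c+1}\Subset U\Subset X$. By Lemma \ref{hb} and (R2) we have $\psi'$ and $Z$ on a neighbourhood of $\oli U$. Write $Z\cap U=C\cup Z'$, where $C$ is the union of the finitely many compact irreducible curves in $Z\cap U$ and $Z'$ is the union of the other irreducible components. Choose open sets $G_0\Subset G\Subset U$ with $\oli{\Omega_{c+1}}\cup C\subset G_0$.

We first remove the poles along $Z'\setminus C$, by a gluing as in \cite{DP}. The space $Z'$ has dimension at most $1$ and contains no compact curve, so it is Stein and has a Stein neighbourhood $N$ in $U$ \cite{Siu}. On $N$ take a smooth strictly psh function $\sigma$ and finitely many holomorphic functions $f_i$ with common zero set $C\cap N$. Let $N_1\Subset N$ be an open neighbourhood of $Z'\cap\oli G$. Near the compact set $\p N_1\cap\oli G$ we have $Z=C$. By the Nullstellensatz, for suitable $M,M'>0$ the function
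$$\sigma'=\sigma+M\log\sum|f_i|^2-M'$$
satisfies $\sigma'\le\psi'$ near $\p N_1\cap\oli G$. Put $\varphi=\max(\psi',\sigma')$ on $G\cap N_1$ and $\varphi=\psi'$ on $G\setminus N_1$. Then $\varphi:G\to[-\infty,+\infty)$ is continuous, $\{\varphi=-\infty\}=C$, and $dd^c\varphi\ge\delta\omega$ for some $\delta>0$.

With $\rho_j$ as in (R1), let $u=\rho_j+2\epsilon_j\delta^{-1}\varphi$, so that $dd^cu\ge\epsilon_j\omega$. For large $j$ we have $u<c$ on $L$, by compactness and monotone convergence. We also have $u>c$ on $\p G_0$, where $\rho_j\ge c+1$ and $\varphi$ is bounded. Thus $D=G_0\cap\{u<c\}$ contains $L\cup C$ and is relatively compact in $G_0$. The function $1/(c-u)$ is a continuous exhaustion of $D$, strongly psh outside the compact set $C$. By \cite{Na}, $D$ is $1$-convex.
\end{proof}

\noindent{\bf Proof of Theorem \ref{criteria}.}
(1) Given $c$, take a $1$-convex open set $D\supset\oli{\Omega_{c+1}}$, and let $D'$ be its Remmert reduction, a normal Stein space. Since $\rho$ is constant on connected compact curves, such a curve lies in $\Omega_{c+1}$ as soon as it meets it, and then belongs to the exceptional set of $D$. As $c$ is arbitrary, the compact curves of $X$ form a locally finite union of disjoint exceptional sets. Contracting them gives a proper modification $X\to X'$ onto a normal surface. Let $\Omega'_c$ be the image of $\Omega_c$.

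The function $\rho$ descends to an upper semicontinuous function $\rho'$ on $D'$, psh outside a finite set. At each point of this set $\rho'$ equals its upper limit, so $\rho'$ is psh by normality. By \cite[Theorem 5.5]{FN}, a psh function on a Stein space is a decreasing limit of smooth strongly psh functions. Hence the sublevel sets of $\rho'$ are Stein and Runge in $D'$. Two of them are $\Omega'_c$ and $\Omega'_{c+1}$, so $\Omega'_c$ is Runge in $\Omega'_{c+1}$. Being an increasing union of Stein open sets, each Runge in the next, $X'$ is Stein.

\medskip

(2) Shrinking the fibred set, we get a proper holomorphic submersion $\pi:V\to\D$ with connected fibres, where $V\Subset X$ and $\D$ is a disc centred at $0$. Let $C=\pi^{-1}(0)$. The pull-backs of semipositive test $2$-forms converging to the Dirac mass at $0$ are closed, so the current $[C]$ is admissible.

For large $c$ let $W_c$ be the component of $\Omega_c$ containing $V$, and let $v$ be given by Theorem \ref{potential} for $T=[C]$. Then $v<0$ on $W_c$, and $v$ tends to $-\infty$ at $C$ and to $0$ at $\p W_c$. So $v:W_c\setminus C\to(-\infty,0)$ is a proper pluriharmonic function. The connected manifold $W_c\setminus C$ contains the fibred set $V\setminus C$, hence it is fibred by Theorem \ref{levels}. The sets $V$ and $W_c\setminus C$ cover $X$, and Lemma \ref{glue} shows that $X$ is fibred. \hfill$\Box$

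\section{Proof of the Main Theorem}\label{main}

In cases i) and ii) the surface is holomorphically convex, with Remmert reduction of dimension $2$ and $1$ respectively. In case iii) holomorphic functions are constant on the levels of $\chi$, hence constant. So the three cases exclude each other.

Assume that neither i) nor ii) holds. By Theorem \ref{criteria}, $X$ carries an admissible current $T\ne0$ and contains no fibred open set. We call \emph{band} a connected open subset of $X$ together with a proper pluriharmonic function to an open interval. Such a function is nonconstant, because the set is noncompact. Every band satisfies (2) of Theorem \ref{levels}.

\subsection{An exhaustion with Levi-flat boundaries}
Fix a connected compact set $S\supset\supp T$. For large $c$ let $W_c$ be the component of $\Omega_c$ containing $S$, and let $v$ be the potential of $T$ on it given by Theorem \ref{potential}. Since $T\ne0$, we have $v<0$. Put $s=\max_Sv$. The set $\{v>s\}$ is open, and $v$ is a proper pluriharmonic function from it to $(s,0)$.

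For a regular value $t\in(s,0)$ the set $\{v<t\}$ is relatively compact in $W_c$ and has smooth boundary $\{v=t\}$. It is connected, since by the maximum principle for $-v$ each of its components meets $S$.

Letting $c\to+\infty$ and $t\to0$, we obtain smoothly bounded domains
$$S\subset D_1\Subset D_2\Subset\cdots,\qquad\bigcup_jD_j=X,$$
and psh functions $v_j$ near $\oli{D_j}$ with $dd^cv_j=T$, such that $v_j$ minus a constant is a defining function of $D_j$. Each component of $\p D_j$ is a level of a band whose function is $v_j$.

\begin{lemma}\label{ends}
The boundary of $D_j$ has at most two components. If it has two, $D_j$ is a band.
\end{lemma}
\begin{proof}
Let $m$ be the number of components. The solutions of $\Delta u=0$ on $D_j$ with locally constant boundary values form a vector space of dimension $m$. We apply Lemma \ref{stokes} with $\gamma=0$ and a defining function which is pluriharmonic near $\p D_j$, and find that every such $u$ is pluriharmonic.

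On the inner side of a fixed boundary component, $u$ is therefore an affine function of $v_j$. If the slope vanishes, $u$ is constant on $D_j$ by analytic continuation. Hence $m\le2$. If $m=2$, the solution with boundary values $0$ and $1$ is a proper map to $(0,1)$.
\end{proof}

Passing to a subsequence, we may assume that the number of components of $\p D_j$ does not depend on $j$.

\subsection{Two boundary components}
Let $\chi_j$ be the function of the band $D_j$. The restriction of $\chi_{j+1}$ to $D_j$ is a nonconstant affine function of $\chi_j$. After affine changes the $\chi_j$ glue to a pluriharmonic function $\chi$ on $X$. A level of $\chi_j$ is compact and open in a level of $\chi_{j+1}$, which is connected, so the two coincide. Thus $D_j=\chi^{-1}(\chi(D_j))$, and $\chi$ is proper onto an open interval. Its levels are connected, so $X$ has two ends. Theorem \ref{levels} gives case iii.1).

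\subsection{One boundary component}
Now $X\setminus\oli{D_j}$ is connected for every $j$, so $X$ has one end. The difference $v_{j+1}-v_j$ is pluriharmonic near $\oli{D_j}$. It is constant on $\p D_j$, which is a level of a band, hence it is constant on $D_j$. After adding constants, the $v_j$ glue to a psh function $v$ on $X$ with $dd^cv=T$.

The values $b_j$ of $v$ on $\p D_j$ increase strictly to a limit $b\le+\infty$. We have $v<b_j$ on $D_j$, and $v\ge b_j$ outside $D_j$ by the minimum principle on $D_k\setminus\oli{D_j}$, $k>j$. So $v<b$, and $v$ tends to $b$ at infinity.

Let $\mathcal W$ be the set of psh functions on $X$ which agree with $v$ outside a compact set. If $w\in\mathcal W$, then $w<b$, and $dd^cw$ has compact support. This support is nonempty, since otherwise $w$ would be constant on $D_j$ for large $j$. Put
$$s(w)=\max_{\supp dd^cw}w\in[-\infty,b),\qquad B_w=\{w>s(w)\}\;.$$
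The set $B_w$ is open, and $w:B_w\to(s(w),b)$ is proper and pluriharmonic. Each component of $B_w$ is mapped onto $(s(w),b)$, so it meets $X\setminus\oli{D_j}$ for every $j$. For large $j$ this connected set lies in $B_w$. Hence $B_w$ is connected, and is a band.

Let $w,w'\in\mathcal W$. On $B_w$ we have $w'=\lambda\circ w$ with $\lambda$ convex and $\lambda(t)=t$ near $b$, so $w'\ge w$. In the same way $w\ge w'$ on $B_{w'}$. If $s(w')\le s(w)$, it follows that $B_w\subset B_{w'}$ and that $w=w'$ on $B_w$. As the levels are connected, $B_w=\{x\in B_{w'}:w'(x)>s(w)\}$. We can therefore define
$$a=\inf_{w\in\mathcal W}s(w),\qquad K=X\setminus\bigcup_{w\in\mathcal W}B_w,\qquad\chi=w\ \text{ on }B_w,$$
and $\chi:X\setminus K\to(a,b)$ is a band.

For $t\in(a,b)$ the set $K_t=K\cup\{\chi\le t\}$ is compact, and its boundary is the connected level $\chi^{-1}(t)$. Since $X$ is connected, so is $K_t$. Hence $K=\bigcap_tK_t$ is compact, nonempty and connected. The sets $X_t=K\cup\{\chi<t\}$ are open and connected; in particular $\chi$ tends to $a$ at $K$. It remains to study the psh functions on $K$. We use the Monge--Amp\`ere operator of Bedford and Taylor \cite{BT}.

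\begin{lemma}\label{mass}
Every locally bounded psh function $u$ on $X$ satisfies $(dd^cu)^2=0$.
\end{lemma}
\begin{proof}
On $X\setminus K$ we have $u=\lambda\circ\chi$ with $\lambda$ convex. Fix $t$ and replace $\lambda$ on $(t,b)$ by a supporting line at $t$. This gives a psh function $\tilde u$, equal to $u$ on $X_t$, such that $dd^c\tilde u$ has compact support. The positive measure $(dd^c\tilde u)^2=dd^c(\tilde u\,dd^c\tilde u)$ then has total mass zero. As $t$ is arbitrary, the lemma follows.
\end{proof}

\begin{propos}\label{core}
Every continuous psh function $u$ on $X$ is constant on $K$.
\end{propos}
\begin{proof}
Write $u=\lambda\circ\chi$ on $X\setminus K$. By the maximum principle on $K_t$, the function $\lambda$ is nondecreasing and $u\le m$ on $K$, where $m=\lim_{t\to a}\lambda(t)$. By continuity $u=m$ on $\p K$.

Suppose that $u(x_0)<c<m$, and let $Y$ be the component of $\{u<c\}$ containing $x_0$. It lies in the interior of $K$ and has the psh exhaustion $1/(c-u)$. By Theorem \ref{criteria}, either $Y$ is a modification of a Stein surface or it carries a nonzero admissible current. We exclude both possibilities.

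\medskip

In the first case there is a holomorphic map $F:Y\to\C^N$ of generic rank $2$. Choose $u(x_0)<c'<c''<c$ and $A>0$ with $A(c''-c')>|F|^2$ on the compact set $Y\cap\{u=c''\}$. Put
$$u'=\begin{cases}\max\big(|F|^2,A(u-c')\big)&\text{on }Y\cap\{u<c''\},\\ \max\big(0,A(u-c')\big)&\text{elsewhere.}\end{cases}$$
This function is continuous and psh on $X$, and equals $|F|^2$ near $x_0$. This contradicts Lemma \ref{mass}.

\medskip

In the second case we have an admissible current $T'\ne0$ on $X$ supported in the interior of $K$. Fix $t\in(a,b)$. Theorem \ref{potential} gives a psh function $v'$ near $K_t$ with $dd^cv'=T'$. On the band $\{a<\chi<t\}$ we have $v'=\alpha\chi+\beta$. If $\alpha\le0$, then $v'$ attains its maximum over $K_t$ at a point of $X_t$, so it is constant on $X_t$, which is impossible. Hence $\alpha>0$.

The function $w$ equal to $(v'-\beta)/\alpha$ on $X_t$ and to $\chi$ on $X\setminus K$ belongs to $\mathcal W$. By the maximum principle $w\le a$ on $K$, so $a$ is finite. By the definition of $a$ we have $s(w)\ge a$. So $w(x)=a$ at some point $x\in\supp T'$. Since $x$ is interior to $K$, the function $w$ is constant near $x$. This contradicts $x\in\supp T'$.
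\end{proof}

This proves case iii.2). As for uniqueness, the number of ends decides whether $K$ is empty. If it is not, every continuous psh function on $X$ attains its minimum on $K$, and the function $\max(\chi,t)$, extended by $t$ on $K$, is continuous and psh with minimum set $K_t$. So $K$ is the set of points where all continuous psh functions attain their minimum. Finally, every pluriharmonic function on $X\setminus K$ is affine in $\chi$. \hfill$\Box$

\section{Consequences and examples}\label{examples}

The first consequence concerns the Levi problem.

\begin{corol}\label{levi}
A connected noncompact complex surface with a psh exhaustion is a modification of a Stein surface if and only if it carries a locally bounded psh function $u$ with $(dd^cu)^2\ne0$.
\end{corol}
\begin{proof}
In case i) take $u=|F|^2$, with $F$ holomorphic of generic rank $2$. In case ii) every psh function is the pull-back of a subharmonic function, and in case iii.1) it is a convex function of $\chi$; in both cases $(dd^cu)^2=0$. Case iii.2) is Lemma \ref{mass}.
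\end{proof}

For instance, a domain in a complex surface which has a psh exhaustion and one strongly pseudoconvex boundary point is a modification of a Stein surface: it suffices to truncate a local strictly psh peak function. This may be compared with the theorem of Diederich and Ohsawa \cite{DO}, where no exhaustion is assumed but the boundary is real analytic.

The next result extends the negativity of compact curves proved in \cite[Section 2]{fine}, and includes the curves contained in $K$.

\begin{corol}\label{curves}
In case iii), every connected compact curve $C\subset X$ different from $K$ is exceptional.
\end{corol}
\begin{proof}
Suppose that $C$ is not exceptional. By Grauert's criterion \cite{Gra}, its intersection matrix is not negative definite. So there is a real divisor $Z\ne0$ supported in $C$ with $Z^2\ge0$. Replacing the coefficients by their absolute values, we may assume that $Z$ is effective.

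By the Poincar\'e--Lelong formula $[Z]=\gamma+dd^c\ell$, where $\ell$ and the smooth closed form $\gamma$ have compact support and $\int\gamma\wedge\gamma=Z^2$. For large $c$, inequality \eqref{ineq} gives $\gamma=dd^cv_\gamma$ on $\Omega_c$. Thus $w=v_\gamma+\ell$ is psh on $\Omega_c$, equals $-\infty$ exactly on $\supp Z$, and is pluriharmonic elsewhere.

Psh functions on a band are finite, so $\supp Z\subset K$ and we are in case iii.2). Taking $\Omega_c\supset K_t$, we see that $w$ is affine in $\chi$ on $X_t\setminus K$, and we extend it to $X$ by the same formula. By Proposition \ref{core} all the functions $\max(w,-N)$ are constant on $K$. Hence $K=\supp Z\subset C$. Since $C$ meets $K$ and all the functions $\max(\chi,t)$ are constant on $C$, we also have $C\subset K$.
\end{proof}

\begin{rem}
The Main Theorem gives new proofs of two known results in the case of manifolds. If $X$ has a nonconstant holomorphic function, it is holomorphically convex \cite{Oh,Vi}. Also, $X$ always has a smooth psh exhaustion \cite{CX}: in case iii.2) take $\lambda\circ\chi$, where $\lambda$ is smooth, convex, constant near $a$ and tends to $+\infty$ at $b$.
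\end{rem}

\begin{rem}
The exception in Theorem \ref{levels} is necessary. If $M$ is a compact connected complex manifold, the function $\log|z(z-1)|$ is proper and pluriharmonic on $M\times(\C\setminus\{0,1\})$, and its low levels are disconnected.
\end{rem}

\begin{rem}
Both subcases of iii) occur. Let $L$ be a flat unitary line bundle of infinite order on a compact Riemann surface, and $\chi=\log\|\cdot\|$. The complement of the zero section is in case iii.1). The total space is in case iii.2), with $K$ the zero section. The surfaces $X^\ast/\langle T\rangle$ of \cite[Section 4]{fine} are in case iii.2), with $\chi$ induced by $|\chi^\ast|$ and $K$ a Levi-flat hypersurface. Finally, the surfaces in cases i), ii) and iii.1) have real analytic psh exhaustions, so Brunella's surface \cite{Bru} is in case iii.2).
\end{rem}

\begin{rem}
Two questions about $K$ are not settled here. We do not describe which compact sets occur as $K$ when there is no real analytic exhaustion. We also do not know whether Proposition \ref{core} holds for discontinuous psh functions; if $K$ has empty interior it does, by upper semicontinuity.
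\end{rem}

\end{document}
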